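# Margulis asymptotics without visibility, expansivity or an entropy gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Margulis's asymptotic formulas for closed geodesics, orbit points and volume growth on every closed manifold without conjugate points that has a contracting closed geodesic. This includes every metric without conjugate points on a closed manifold with hyperbolic or relatively hyperbolic fundamental group. We prove the same formulas for every Riemannian metric on a closed orientable surface of genus at least two, with conjugate points allowed. The main step shows that the visibility axiom holds automatically at almost every point at infinity.

## 1. Introduction

Let $M$ be a closed connected smooth Riemannian manifold of dimension at least two. Let $X$ be its universal cover, $\Gamma$ the deck group and $h$ the volume entropy. If $M$ has no conjugate points, $h$ is also the topological entropy of the geodesic flow [FM]. Let $P(T)$ be the number of nontrivial free homotopy classes of oriented loops that contain a closed geodesic of length at most $T$.

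A minimizing line $c$ in $X$ is **contracting** if there is $D>0$ with the following property. Whenever $c(s),c(t)$ are nearest points of $c$ to $x,y$ and $|s-t|>D$, every minimizing segment from $x$ to $y$ passes within $D$ of both $c(s)$ and $c(t)$. Equivalently, balls disjoint from $c$ have uniformly bounded projections to $c$ [ACT]. This is the coarse form of the rank-one condition.

**Theorem A.** *Assume one of the following.*

* **(I)** *$M$ has no conjugate points, and some closed geodesic lifts to a contracting line.*
* **(II)** *$M$ is an orientable surface of genus at least two, with an arbitrary Riemannian metric.*

*Then*
$$P(T)\sim \frac{e^{hT}}{hT}.$$
*Moreover, there is a positive continuous function $\rho$ on $M$ such that, for all $x,y\in X$,*
$$\#\{g\in\Gamma: d(x,gy)\le T\}\sim \rho(x)\rho(y)e^{hT},\qquad 
\operatorname{vol}B(x,T)\sim \rho(x)\Big(\int_M\rho\Big)e^{hT}.$$

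A contracting closed geodesic exists in (I) whenever $\Gamma$ is hyperbolic, or hyperbolic relative to proper subgroups. It also exists in rank-one nonpositive curvature. See [ACT, Part 2] for these facts. We obtain a statement whose only additional hypothesis is topological.

**Corollary.** *The formulas hold for every metric without conjugate points on a closed manifold of dimension at least two whose fundamental group is hyperbolic or relatively hyperbolic.*

### Previous results

Margulis [Ma] proved these formulas in negative curvature. In rank-one nonpositive curvature they are due to Ricks [Ri] and Link [Li]. Wu [W1] counted closed geodesics on rank-one manifolds without focal points. For surfaces without conjugate points, see Climenhaga–Knieper–War [CKW] and Pollicott–War [PW].

In higher dimensions, work on manifolds without conjugate points has gone through uniqueness of the measure of maximal entropy.

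* [CKW] assumes a negatively curved background metric, divergence of geodesic rays, and a unique, almost expansive measure of maximal entropy.
* Mamani and Ruggiero [MR] obtain uniqueness from the visibility axiom and an entropy gap. They verify the gap when the Green bundles are continuous and there is a hyperbolic closed geodesic. Wu [W2] proves Margulis's formulas under these last hypotheses.
* Knieper [Kn] assumes that $\Gamma$ is hyperbolic and residually finite and that rays diverge. He also assumes either that non-expansive measures have less than maximal entropy, or that the flow is entropy-expansive at a large scale and its expansive set has interior.

Precise counting is also known for strongly hyperbolic metrics on groups [Ca] and for suitable continuous cocycles of convergence groups [BCZZ]. Those theories require a continuous Busemann cocycle on the boundary of the group. Without such regularity, the known estimates hold up to multiplicative constants [CK, Ya, GY], and Coulon [Co] proved ergodicity of an associated flow.

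### What is new

Case (I) removes the hypotheses of visibility, divergence, expansivity, entropy gap, continuity of Green bundles and residual finiteness. It also allows non-hyperbolic fundamental groups. Case (II) removes every hypothesis on the metric of the surface.

Both cases rest on the following theorem, whose terms are defined in §2 and §5.

**Theorem B.** *In cases (I) and (II), Patterson–Sullivan almost every horofunction is a visibility point. The Bowen–Margulis measure on the space of strips is finite and mixing.*

The space of strips plays the role of the factor in [MR]: geodesics with the same endpoints are identified. We do not prove that the geodesic flow on $SM$ has a unique measure of maximal entropy. The proof shows that counting does not require this.

The main new arguments are Proposition 3.5, which passes from one visibility point to almost every point, and §4.1, which produces one from recurrence of Liouville measure. The mixing argument adapts Babillot's [Ba], and the passage from mixing to counting follows the scheme of Margulis and Roblin [Ro].

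## 2. Preliminaries

Segments, rays and lines are minimizing unit-speed geodesics in $X$. Fix $o\in X$, and write $|x|=d(o,x)$, $|g|=|go|$ and $\Delta=\operatorname{diam}M$. Put $\ell(\gamma)=\min_x d(x,\gamma x)$. Then $P(T)$ counts the nontrivial conjugacy classes with $\ell\le T$.

We use two standard facts, valid in both cases.

* $\Gamma$ is torsion-free, and each $\gamma\ne1$ has an **axis**, a line $c$ with $\gamma c(t)=c(t+\ell(\gamma))$. For surfaces see [Mo, FHS]. An axis of $\gamma$ is an axis of its positive powers.
* Some $\sigma\in\Gamma$ has a contracting axis. Since $\Gamma$ is not virtually cyclic, it contains a nonabelian free group [DGO]. Hence $h>0$.

### Horofunctions

For $z\in X$ let $b_z=d(\cdot,z)-|z|$. The closure of these functions under locally uniform convergence is a compact metrizable space $\bar X=X\sqcup\partial X$. We write $b_\xi$ for the function corresponding to $\xi\in\bar X$. The group acts by
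$$b_{g\xi}(x)=b_\xi(g^{-1}x)-b_\xi(g^{-1}o).$$

Along any ray $c$, the function $b_\xi(c(t))+t$ is nondecreasing. We say that $\xi$ **calibrates** $c$ if it is constant. Each $\xi\in\partial X$ calibrates a ray from each $x$: take a limit of segments $[x,z_k]$ with $z_k\to\xi$. Each ray $c$ converges to a point $c^+\in\partial X$ that calibrates it. A line has two endpoints $c^\pm$, and by the triangle inequality $b_{c^-}+b_{c^+}$ attains its minimum along $c$.

Define
$$\langle\xi,\eta\rangle=-\inf_X(b_\xi+b_\eta)\in[0,\infty].$$
This is twice the Gromov product. It is lower semicontinuous, and it is infinite on the diagonal of $\partial X$. For $z\in X$,
$$\langle z,\eta\rangle=|z|-b_\eta(z),\qquad 
\langle g\xi,g\eta\rangle=\langle\xi,\eta\rangle+b_\xi(g^{-1}o)+b_\eta(g^{-1}o).\tag{2.1}$$
Consequently the cross-ratio
$$[\xi,\xi';\eta,\eta']=\langle\xi,\eta'\rangle+\langle\xi',\eta\rangle-\langle\xi,\eta\rangle-\langle\xi',\eta'\rangle$$
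is $\Gamma$-invariant where its terms are finite.

Patterson's construction [BM, Co] gives a probability measure $\nu$ on $\partial X$ with
$$\frac{d(g_*\nu)}{d\nu}(\xi)=e^{-hb_\xi(go)}.\tag{2.2}$$
Define open shadows $S_r(g)=\{\xi\in\bar X:b_\xi(go)<r-|g|\}$. Call a finite measure $\lambda$ on $\partial X$ **tame** if $\lambda(S_r(g))\le C_re^{-h|g|}$ for all $r$ and $g$. By (2.2), $\nu$ is tame and $\nu(gA)\ge e^{-h|g|}\nu(A)$.

If $\xi$ calibrates a ray $c$ from $o$, then
$$d(go,c(t))\le\Delta\quad\Longrightarrow\quad \xi\in S_{2\Delta+1}(g).\tag{2.3}$$
In particular, $\nu$ has no atoms.

### Visibility points

A compact set $B\subset X$ **separates** $\xi,\eta\in\bar X$ if they have open neighborhoods $U,V$ such that every segment from $U\cap X$ to $V\cap X$ meets $B$. In that case
$$\langle\xi',\eta'\rangle=-\min_B(b_{\xi'}+b_{\eta'})\qquad\text{on }U\times V.\tag{2.4}$$
Indeed, the inequality $b_{\xi'}+b_{\eta'}\ge\min_B(b_{\xi'}+b_{\eta'})$ holds when $\xi',\eta'\in X$, and it passes to limits. Thus the product is finite and continuous near a separated pair.

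If $B$ separates $x\in X$ from $\eta$, then (2.4) reads $b_\eta(x)=\min_{w\in B}(d(x,w)+b_\eta(w))$. This gives a maximum principle. If $B$ separates every point of $K\subset X$ from both $\eta$ and $\zeta$, then
$$\operatorname{osc}_K(b_\eta-b_\zeta)\le\operatorname{osc}_B(b_\eta-b_\zeta)\le2\operatorname{diam}B,\tag{2.5}$$
where $\operatorname{osc}=\sup-\inf$.

A point $\eta\in\partial X$ is a **visibility point** if every other point of $\bar X$ is separated from it by some compact set. Separation is an open condition on pairs, so these points form a $\Gamma$-invariant $G_\delta$ set $\mathcal V$. By (2.4) and compactness,
$$\xi_n\to\eta\in\mathcal V,\quad\langle\xi_n,\zeta_n\rangle\to\infty\quad\Longrightarrow\quad\zeta_n\to\eta.\tag{2.6}$$

## 3. One visibility point is enough

A **gate** is a pair $(\theta,B)$, with $\theta:\bar X\to\mathbb R$ continuous and $B\subset X$ compact, such that:

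* **(G1)** every segment $[x,y]$ with $|\theta(x)-\theta(y)|>1$ meets $B$;
* **(G2)** both $\{\theta>10\}$ and $\{\theta<-10\}$ have positive $\nu$-measure.

Put $\delta_g(\xi,\eta)=|\theta(g^{-1}\xi)-\theta(g^{-1}\eta)|$. If $\delta_g(\xi,\eta)>1$, then $gB$ separates $\xi$ and $\eta$. For compact $K\subset X$, (G1) gives
$$\delta_g\le1\text{ on }K\times K\quad\text{for all but finitely many }g.\tag{3.1}$$

**Lemma 3.1.** *Let $c$ be a contracting axis of $\sigma$. There is a gate with $\theta(c(\pm t))=\pm20$ for all large $t$.*

*Proof.* Let $D$ be the contraction constant, and let $c(p(x))$ be any nearest point to $x$. Contraction gives
$$0\le d(x,c)+|t-p(x)|-d(x,c(t))\le2D.\tag{3.2}$$
Put $L=120D$, $B=\bar B(c(0),L+D)$ and
$$\theta(z)=\frac{b_z(c(-L))-b_z(c(L))}{12D}.$$
If $\bar p$ is $p$ truncated to $[-L,L]$, then $|6D\theta-\bar p|\le D$ on $X$.

Suppose $\theta(y)-\theta(x)>1$. Choose $z\in[x,y]$ at which $\theta$ is the average of these two values. Then $\bar p(x)+D<\bar p(z)<\bar p(y)-D$. Hence $|p(z)|<L$, and $[x,z]$ passes within $D$ of $c(p(z))$. This proves (G1).

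Suppose $\nu(\theta>10)=0$. Then almost every $\eta$ satisfies $\theta(\sigma^n\eta)\le10$ for all $n$. Since $p\ge L$ implies $\theta>19$, any sequence $z_k\to\eta$ in $X$ has $p(z_k)\to-\infty$. By (3.2),
$$b_\eta(c(-t))-b_\eta(c(0))\le2D-t\qquad(t\ge0).$$
So almost every $\eta$ lies in $\bigcap_{n\ge1} S_r(\sigma^{-n})$ for a fixed $r$. This set is null by tameness, a contradiction. The other half of (G2) is symmetric. ∎

Fix any gate. A segment, ray or line **crosses $g$** if it has a subsegment $[x,y]$ with
$$\delta_g(x,y)>7,\qquad d(x,gB),\ d(y,gB)>\operatorname{diam}B.$$
We call $\delta_g(x,y)$ the **gap**. Crossing is stable under small perturbations.

The subsegment $[x,y]$ meets $gB$. By minimality, the rest of the geodesic does not. Thus points $x'$ before $x$ and $y'$ after $y$, including endpoints at infinity, satisfy
$$\delta_g(x',x)\le1,\qquad\delta_g(y,y')\le1,\qquad\delta_g(x',y')>5.\tag{3.3}$$

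A geodesic is **free** if it crosses no $g$. Let $N(R)$ count the $g$ for which some free segment of length $R$ joins $\bar B(o,\Delta)$ to $\bar B(go,\Delta)$. The next lemma is a version, for arbitrary gates, of estimates of Yang [Ya].

**Lemma 3.2.** *There are $C$ and $0<h'<h$ such that $\#\{g:|g|\le R\}\le Ce^{hR}$ and $N(R)\le Ce^{h'R}$.*

*Proof.* Let $O_g=\{\eta\in\bar X:\delta_g(o,\eta)>10\}$. This open set contains $g\{\theta>10\}$ or $g\{\theta<-10\}$. Hence
$$\nu(O_g)\ge C^{-1}e^{-h|g|}.$$
If finitely many sets $O_g$ have a common point, they have a common point $z\in X$. A segment $[o,z]$ then meets all the corresponding sets $gB$. So the sets $O_g$ with $n\le|g|\le n+1$ have multiplicity bounded independently of $n$. The first estimate follows.

Let $E$ be the set of elements counted by some $N(R)$. We claim that, for a large constant $R_0$,
$$O_g\cap O_{g'}=\varnothing\quad\text{if }g'\in E,\quad |g|\ge R_0,\quad |g'|\ge|g|+R_0.$$
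Otherwise take $z\in X$ in the intersection, a point $w\in[o,z]\cap g'B$, and a free segment $[x,y]$ associated with $g'$. For large $R_0$, the segments $[o,x]$, $[y,w]$ and $[w,z]$ stay more than $\operatorname{diam}B$ from $gB$. Hence $\delta_g(x,y)>10-3$, and $[x,y]$ crosses $g$. This proves the claim.

The whole family $(O_g)_{g\in E}$ therefore has bounded multiplicity. Thus $\sum_{g\in E}e^{-h|g|}<\infty$, and $e^{-hR}N(R)\to0$. Cutting a free segment in two gives $N(R+R')\le N(R)N(R')$. Choose $R_1>0$ with $N(R_1)<e^{hR_1}$ and iterate. ∎

Call $\eta\in\partial X$ **conical** for the gate if $\delta_g(o,\eta)>4$ for infinitely many $g$. By (3.1) and (3.3), a ray that crosses infinitely many $g$ has a conical endpoint.

**Lemma 3.3.** *For every tame measure, almost every point is conical.*

*Proof.* Let $\eta$ be non-conical, and let $c$ be a limit of segments $[o,z_j]$ with $z_j\to\eta$. If $c$ crosses $g$, so does $[o,z_j]$ for large $j$, and therefore $\delta_g(o,\eta)\ge5$. Hence $c$ crosses only finitely many $g$, and $c|_{[k,\infty)}$ is free for some integer $k$.

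Fix $k$ and apply (2.3) at time $k+n$. All such $\eta$ are covered by at most $C_kN(n)$ shadows, each of measure $O(e^{-hn})$. Let $n\to\infty$. ∎

Write $d_\infty(\eta,\zeta)=\operatorname{osc}_X(b_\eta-b_\zeta)$ and $[\eta]=\{\zeta\in\bar X:d_\infty(\eta,\zeta)<\infty\}$. Put $r_B=2\operatorname{diam}B$.

**Lemma 3.4.** *For conical $\eta$ and $\zeta\in\bar X$, the following are equivalent:*

1. *$\zeta\in[\eta]$;*
2. *$\langle\zeta,\eta\rangle=\infty$;*
3. *no compact set separates $\zeta$ and $\eta$;*
4. *$\delta_g(\zeta,\eta)\le1$ for all $g$;*
5. *$d_\infty(\zeta,\eta)\le r_B$.*

*In particular, a conical point $\eta$ with $[\eta]=\{\eta\}$ lies in $\mathcal V$.*

*Proof.* Since $b_\eta$ is unbounded below, (1) implies (2). The implications (2)⇒(3)⇒(4) and (5)⇒(1) are immediate. Assume (4). By conicality and (3.1), for each compact $K\subset X$ some $gB$ separates every point of $K$ from both $\eta$ and $\zeta$. Now (2.5) gives (5). ∎

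**Proposition 3.5.** *We have $\mathcal V\subset\operatorname{supp}\nu$. If $\mathcal V\neq\varnothing$, then every tame measure is carried by $\mathcal V$.*

*Proof.* Let $\eta_0\in\mathcal V$. By cocompactness and (2.6), there are $g_n$ with $g_no\to\eta_0$. Pick $\zeta_n\in O_{g_n}\cap\operatorname{supp}\nu$. Since $g_nB$ separates $o$ from $\zeta_n$, we have $b_{\zeta_n}(g_no)=-|g_n|+O(1)$. Hence $\zeta_n\to\eta_0$ by (2.6). This proves the first assertion.

Fix $\varepsilon>0$. We build a new gate across which cross-ratios are small. Choose an open neighborhood $V_0$ of $\eta_0$ in $\bar X$ with $\nu(V_0)<1$. Inductively choose open neighborhoods $V_{i+1}$ of $\eta_0$, with $\overline{V_{i+1}}\subset V_i$, and compact sets $B_i\subset X$ such that:

* every segment from $X\setminus V_i$ to $X\cap V_{i+1}$ meets $B_i$;
* $|\langle\xi,\eta\rangle-\langle\xi,\eta_0\rangle|\le\varepsilon$ whenever $\xi\notin V_i$ and $\eta\in V_{i+1}$.

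This is possible by (2.4), because $\bar X\setminus V_i$ is compact and $\eta_0\in\mathcal V$.

Take continuous $\chi_i:\bar X\to[0,1]$ equal to $1$ on $V_{i+1}$ and to $0$ off $V_i$. Put
$$\theta=-11+\tfrac12\sum_{i=0}^{43}\chi_i,\qquad B=\bigcup_{i=0}^{43}B_i.$$
If $a,b\in[-11,11]$ and $b-a>1$, then for some $i\le43$ the set $\{\theta\le a\}$ misses $V_i$ and $\{\theta\ge b\}\subset V_{i+1}$. So (G1) holds. Property (G2) holds because $\nu(V_0)<1$ and $\eta_0\in\operatorname{supp}\nu$. Moreover, the cross-ratio of a pair in $\{\theta\le a\}$ with a pair in $\{\theta\ge b\}$, in either order, has absolute value at most $4\varepsilon$.

Let $\eta$ be conical for this gate, and let $\zeta\in[\eta]$ and $x\in X$. There is $g$ with
$$\delta_g(o,x)\le1,\qquad\delta_g(\eta,\zeta)\le1,\qquad\delta_g(o,\eta)>4.$$
Invariance of the cross-ratio gives
$$|b_\zeta(x)-b_\eta(x)|=|[o,x;\eta,\zeta]|\le4\varepsilon.$$
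By Lemma 3.3, almost every $\eta$ is conical for all the gates obtained with $\varepsilon=1,\frac12,\frac13,\dots$. Such a point has $[\eta]=\{\eta\}$, so it lies in $\mathcal V$. ∎

## 4. Visibility points exist

**Proposition 4.1.** *In cases (I) and (II), there are lines $c,c_1,c_2,\dots$ with endpoints in $\mathcal V$ such that $c_k^\pm\to c^\pm$, and each $c_k$ meets $c$ at a point where their tangent vectors differ.*

### 4.1. Proof in case (I)

Every geodesic of $X$ is now minimizing. For $v\in SX$, let $c_v$ be its forward ray and $v^+$ its endpoint.

Each $\zeta\in\partial X$ calibrates exactly one ray from each point $y$. To see this, extend segments $[y,z_k]$, with $z_k\to\zeta$, backwards. In the limit we get a line through $y$ calibrated by $\zeta$. Its backward half followed by any calibrated ray from $y$ is minimizing, so it has no corner.

Let $w(y,\zeta)$ be the initial vector of this ray. By uniqueness, $w$ is continuous. Wherever $b_\zeta$ is differentiable, its gradient is $-w(\cdot,\zeta)$. Thus the values of $w(\cdot,\zeta)$ on a dense set determine $\zeta$.

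Use the gate of Lemma 3.1. Call $v$ **recurrent** if $\gamma_n^{-1}\dot c_v(t_n)\to v$ for some $t_n\to+\infty$ and $\gamma_n\in\Gamma$. If such a ray crosses $g$, then it crosses $\gamma_ng$ for all large $n$. In particular, $v^+$ is then conical.

The next lemma is analogous to the fact in weak KAM theory that all solutions calibrate the orbits in the Aubry set.

**Lemma 4.2.** *Let $v\in S_xX$ be recurrent, and suppose that $c_v$ crosses some $g$. Then $w(x,\zeta)=v$ for every $\zeta\in[v^+]$.*

*Proof.* The set $Z=\{\zeta\in\partial X:w(x,\zeta)=v\}$ is closed. It lies in $[v^+]$ by Lemma 3.4(2).

For $\zeta\in[v^+]$, the function $b_\zeta(c_v(t))+t$ is bounded and nondecreasing, so it converges. Therefore every accumulation point of $\gamma_n^{-1}\zeta$ calibrates $c_v$ and lies in $Z$.

Let $K\subset X$ be compact. For large $n$, the set $\gamma_ngB$ separates every point of $K$ from every point of $[v^+]$, by (3.1), (3.3) and Lemma 3.4(4). Let $\zeta,\zeta'\in[v^+]$, and suppose that $\gamma_n^{-1}\zeta\to\hat\zeta$ and $\gamma_n^{-1}\zeta'\to\hat\zeta'$ along a subsequence. Apply (2.5), pass to the limit, and exhaust $X$ by sets $K$. This gives
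$$d_\infty(\zeta,\zeta')\le\operatorname{osc}_{gB}(b_{\hat\zeta}-b_{\hat\zeta'})\le d_\infty(\hat\zeta,\hat\zeta').\tag{4.1}$$

Consider finite subsets of $[v^+]$ whose pairwise $d_\infty$-distances are at least $\varepsilon$. By (4.1), each yields such a subset of $Z$, of the same size, whose functions are already $\varepsilon$-separated on $gB$. The Arzelà–Ascoli theorem bounds this size.

Take a subset of the largest possible size. The resulting subset of $Z$ also has the largest possible size, so it is $\varepsilon$-dense in $[v^+]$. Since $\varepsilon$ is arbitrary and $Z$ is closed, $Z=[v^+]$. ∎

Lemma 4.2 controls $[v^+]$ at one footpoint. We use Baire's theorem to control it at a dense set of footpoints simultaneously. Define compact sets, decreasing in $t$, by
$$V(v,t)=\{\zeta\in\partial X:b_\zeta(c_v(t))-b_\zeta(c_v(0))\le r_B-t\}.$$
If a conical point $\eta$ calibrates $c_v$, parts (2) and (5) of Lemma 3.4 give
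$$\bigcap_tV(v,t)=[\eta].\tag{4.2}$$

Let $\mathcal O$ be the open, $\Gamma$-invariant set of vectors whose rays cross some $g$ with gap greater than $9$. Both $\mathcal O$ and $-\mathcal O$ contain the tangent vectors of the contracting axis.

By Poincaré recurrence for Liouville measure, recurrent vectors have full measure and form a dense $G_\delta$ set. By Fubini's theorem, there is a countable dense set $Y\subset X$ such that recurrent vectors are dense in $S_yX$ for every $y\in Y$. For $y\in Y$ and $\varepsilon>0$, put
$$E(y,\varepsilon)=\{v\in\mathcal O:\operatorname{diam}w(y,V(v,t))<\varepsilon\text{ for some }t\}.$$
This set is open, because $V(v,t)$ is upper semicontinuous in $v$.

*Claim: $E(y,\varepsilon)$ is dense in $\mathcal O$.*

Let $\mathcal U\subset\mathcal O$ be open and nonempty. Choose a recurrent $v\in\mathcal U$, with footpoint $x$. By Lemma 4.2 and (4.2), there is $t$ with
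$$w(x,V(v,t))\subset\mathcal U.$$
The ray $c_v$ crosses infinitely many $g$ with gap greater than $9$. Choose one, with crossing subsegment $[p,q]$, such that $\delta_g\le1$ on pairs from $\{x,y,c_v(t)\}$ and $d(y,gB)>\operatorname{diam}B$. By (3.3), $\delta_g(y,q)>7$ and $\delta_g(y,v^+)>6$.

Thus $[y,q]$ crosses $g$. Take a recurrent $u\in S_yX$ so close to its initial vector that $c_u$ crosses $g$ along an initial subsegment. Then $\delta_g(y,u^+)>6$. So $gB$ separates both $x$ and $c_v(t)$ from both $u^+$ and $v^+$. By (2.5), $u^+\in V(v,t)$. Hence $v'=w(x,u^+)$ lies in $\mathcal U$.

The conical point $u^+$ calibrates $c_{v'}$, so the sets $V(v',s)$ decrease to $[u^+]$. By Lemma 4.2, $w(y,\cdot)$ is constant on $[u^+]$. Therefore $v'\in E(y,\varepsilon)$, proving the claim.

A residual set of $v\in\mathcal O$ is consequently recurrent and lies in every $E(y,1/k)$. For these vectors, $v^+$ is conical and $w(y,\cdot)$ is constant on $[v^+]$ for all $y\in Y$. Thus $[v^+]=\{v^+\}$ and $v^+\in\mathcal V$.

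It follows that a residual set of vectors in $\mathcal O\cap(-\mathcal O)$ generates lines with both endpoints in $\mathcal V$. By the Kuratowski–Ulam theorem, some sphere $S_xX$ contains such vectors $v$ and $v_k\to v$ with $v_k\ne v$. Every accumulation point of $v_k^+$ calibrates $c_v$. It therefore has infinite product with $v^+$, and so equals $v^+$. The same holds backwards. These are the required lines. ∎

### 4.2. Proof in case (II)

Almost everywhere uniqueness of Busemann functions on surfaces is due to Schröder [Sc]. We give the short argument needed here.

The cover $X$ is Gromov hyperbolic, and its Gromov compactification $X\cup S^1$ is a closed disc. The identity extends to a continuous map $\pi:\bar X\to X\cup S^1$. Rays calibrated by $\xi$ converge to $\pi(\xi)$, and points with different images are separated by a compact set. Thus $\xi\in\mathcal V$ whenever it is the only point over $\pi(\xi)\in S^1$.

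Fix $x$. Distinct rays from $x$ do not meet again. If two of them converge to the same $a\in S^1$, they bound a Jordan domain whose closure meets $S^1$ only at $a$. A ray from $x$ with another endpoint cannot enter this domain. Domains belonging to different points $a$ are therefore disjoint, so only countably many $a$ occur.

The set of pairs $(x,a)$ joined by two distinct rays is $\sigma$-compact. By Fubini's theorem, Lebesgue almost every $a$ is joined to almost every $x$ by a unique ray. Two horofunctions over such an $a$ have equal gradients almost everywhere, so they coincide.

Among these points of $S^1$, choose $a^-\ne a^+$ and pairs $(a_k^-,a_k^+)\to(a^-,a^+)$ linked with $(a^-,a^+)$. Join the pairs by lines $c$ and $c_k$. Linking forces $c_k$ to meet $c$, necessarily with a different tangent vector. Finally, $c_k^\pm\to c^\pm$ because $\pi^{-1}(a^\pm)$ are single points. ∎

### 4.3. Consequences

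By Propositions 3.5 and 4.1, **every tame measure is carried by $\mathcal V$**. In particular $\nu(\mathcal V)=1$.

**Lemma 4.3.** *The cross-ratios $[c^-,c_k^-;c^+,c_k^+]$ are positive and tend to zero.*

*Proof.* They tend to zero because the product is continuous near $(c^-,c^+)$. Parametrize the lines so that $c(0)=c_k(0)=x$. The infima defining $\langle c^-,c^+\rangle$ and $\langle c_k^-,c_k^+\rangle$ are attained at $x$. Cutting the corner gives $d(c(-1),c_k(1))<2$. Hence $b_{c^-}+b_{c_k^+}$ is strictly smaller at $c(-1)$ than at $x$. Evaluate the remaining sum $b_{c_k^-}+b_{c^+}$ at $x$ and add the four terms. ∎

## 5. Mixing on the space of strips

Let $\Omega\subset\partial X\times\partial X$ consist of the separated pairs that have a neighborhood on which, for some constant $C$,
$$|x|\le\max\{b_\xi(x),b_\eta(x)\}+C\qquad\text{for all }x\in X.\tag{5.1}$$
This set is open, symmetric and $\Gamma$-invariant.

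It contains every pair of distinct points $\xi,\eta\in\mathcal V$. Otherwise there would be $\xi_n\to\xi$, $\eta_n\to\eta$ and $x_n\in X$ with both $\langle x_n,\xi_n\rangle$ and $\langle x_n,\eta_n\rangle$ tending to infinity. By (2.6), $x_n$ would converge to both $\xi$ and $\eta$. Hence $\Omega$ has full $\nu\otimes\nu$-measure.

On $\Omega\times\mathbb R$ define
$$\begin{aligned}
g(\xi,\eta,s)&=(g\xi,g\eta,s+b_\eta(g^{-1}o)),&\psi_t(\xi,\eta,s)&=(\xi,\eta,s+t),\\
\iota(\xi,\eta,s)&=(\eta,\xi,\langle\xi,\eta\rangle-s),&d\tilde m&=e^{h\langle\xi,\eta\rangle}\,d\nu(\xi)\,d\nu(\eta)\,ds.
\end{aligned}$$
By (2.1) and (2.2), these maps preserve $\tilde m$. The flow $\psi$ and the flip $\iota$ commute with $\Gamma$, and $\iota$ reverses $\psi$.

Suppose that $y=(\xi,\eta,s)$ and $g^{-1}\psi_Ty$ lie in a fixed compact set, where $T\ge0$. Then $b_\eta(go)=-T+O(1)$, and (2.1) gives $b_\xi(go)=T+O(1)$. By (5.1),
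$$|g|=T+O(1).\tag{5.2}$$
Taking $T=0$ shows that the action is proper. It is free because $\Gamma$ is torsion-free.

The **space of strips** is $W=\Gamma\backslash(\Omega\times\mathbb R)$. Its **Bowen–Margulis measure** $m$ is induced by $\tilde m$. For $F\in C_c(\Omega\times\mathbb R)$ put $\bar F=\sum_gF\circ g$. The number of nonzero terms is uniformly bounded, and every function in $C_c(W)$ has this form.

**Proposition 5.1.** *The measure $m$ is finite and mixing for $\psi$.*

*Proof.* **Finiteness.** For $(\xi,\eta)\in\Omega$, the function $b_\xi+b_\eta$ attains its minimum, by (2.4). It stays minimal along the rays from a minimum point calibrated by $\xi$ or by $\eta$. So for each $s$ there is a minimum point $x$ with $b_\eta(x)=-s$. Translating $x$ into $\bar B(o,\Delta)$ shows that every $\Gamma$-orbit meets
$$Q=\{(\xi,\eta,s)\in\Omega\times\mathbb R:\langle\xi,\eta\rangle\le2\Delta,\ |s|\le\Delta\}.$$
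This set has finite $\tilde m$-measure.

**Contraction.** Let $\xi,\xi',\eta\in\mathcal V$ be distinct. We claim that
$$\bar F(\xi,\eta,t)-\bar F(\xi',\eta,t)\to0\qquad(t\to+\infty).\tag{5.3}$$
If $g_n^{-1}$ contributes to either sum at times $t_n\to\infty$, then $b_\eta(g_no)\to-\infty$. By (2.6), $g_nx\to\eta$ for every $x$. The function
$$(b_\xi-b_{\xi'})(z)=\langle z,\xi'\rangle-\langle z,\xi\rangle$$
has a finite limit as $z\to\eta$. Hence $b_{g_n^{-1}\xi}-b_{g_n^{-1}\xi'}\to0$ locally uniformly. The other two coordinates of the translated points agree. Since $F$, extended by zero to $\partial X\times\partial X\times\mathbb R$, is uniformly continuous, (5.3) follows.

**Weak limits.** Work in real $L^2(m)$. Let $\mathcal L$ be the closed subspace of functions whose lifts are almost everywhere independent of $\xi$. Every weak limit of $\bar F\circ\psi_{t_n}$, with $t_n\to+\infty$, lies in $\mathcal L$. Indeed, by the Banach–Saks theorem it is an almost everywhere limit of Cesàro means of a subsequence, and (5.3) applies.

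By density, if $k\perp\mathcal L$, then $\int k\,(f\circ\psi_t)\,dm\to0$ as $t\to+\infty$ for every $f\in L^2(m)$. Take $f=k$. The autocorrelation of $k$ is even, so it tends to zero in both time directions. Test against the translates of $k$ and against their orthogonal complement. This shows that $k$ belongs to the closed subspace
$$\mathcal H=\{k:k\circ\psi_t\rightharpoonup0\text{ as }|t|\to\infty\}.$$
Thus $\mathcal H^\perp\subset\mathcal L$.

**Periods.** The space $\mathcal H^\perp$ is invariant under $\iota$. Each $k\in\mathcal H^\perp$ can therefore be written almost everywhere as
$$k(\xi,\eta,s)=k_1(\eta,s)=k_2(\xi,\langle\xi,\eta\rangle-s).$$
By Fubini's theorem, almost all the locally integrable functions $k_1(\eta,\cdot)$ have the same closed group of periods $\Pi\subset\mathbb R$. Applying the identity four times gives $[\xi,\xi';\eta,\eta']\in\Pi$ for almost every quadruple.

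The cross-ratio is continuous near the quadruples of Lemma 4.3 for large indices, and $\mathcal V\subset\operatorname{supp}\nu$. So $\Pi$ contains arbitrarily small positive numbers, and $\Pi=\mathbb R$. Then $k$ is both a function of $\eta$ alone and a function of $\xi$ alone, so it is constant. Hence $\mathcal H$ contains all functions of mean zero, which is mixing. ∎

This completes the proof of Theorem B.

## 6. Orbit points and volume

We use the following standard extension of the portmanteau theorem.

**(P)** *Let $\mu_n\to\mu$ vaguely. Let $k_n$ be uniformly bounded functions that vanish outside a fixed compact set. Suppose that, for $\mu$-almost every $z$, we have $\limsup k_{n_j}(z_j)\le k(z)$ whenever $n_j\to\infty$ and points $z_j\in\operatorname{supp}\mu_{n_j}$ tend to $z$. Then $\limsup\int k_n\,d\mu_n\le\int k\,d\mu$.*

Applying (P) to $\pm k_n$ gives the corresponding statement for limits.

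**Proposition 6.1.** *On $\bar X\times\bar X\times\mathbb R$, the measures*
$$\mu_T=\sum_{g\in\Gamma}e^{-h|g|}\operatorname{Dirac}(g^{-1}o,\,go,\,|g|-T)$$
*converge vaguely to $\mu_*=m(W)^{-1}\,\nu\otimes\nu\otimes d\tau$.*

*Proof.* By Lemma 3.2, these measures are uniformly bounded on compact sets. Let $\mu$ be a subsequential limit. It is carried by $\partial X\times\partial X\times\mathbb R$.

Restrict the last coordinate to a bounded open interval. If $go\in S_r(k)$, then $d(ko,go)<|g|-|k|+r$. By Lemma 3.2, at most $C_re^{h(T-|k|)}$ of the relevant $g$ satisfy this. Since shadows are open, the second marginal of the restricted limit is tame. By symmetry, so is the first. Hence $\mu$ is carried by $\mathcal V\times\mathcal V\times\mathbb R$.

Fix $\alpha_0,\beta_0\in\mathcal V$. Let $\varphi_1,\varphi_2\in C(\partial X)$ be supported in sufficiently small neighborhoods of $\beta_0,\alpha_0$, respectively. We can choose $a_i\in C(\partial X)$ with $\int a_i\,d\nu=1$ and $\operatorname{supp}a_i\times\operatorname{supp}\varphi_i\subset\Omega$. For $f_i\in C_c(\mathbb R)$, put
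$$F_i(\xi,\eta,s)=a_i(\xi)\varphi_i(\eta)f_i(s)e^{-h\langle\xi,\eta\rangle},\qquad 
I_T(g)=\int F_1(y)F_2(\iota g^{-1}\psi_Ty)\,d\tilde m(y).$$
Mixing gives
$$\sum_gI_T(g)\longrightarrow\int\varphi_2(\alpha)\varphi_1(\beta)(f_1*f_2)(\tau)\,d\mu_*(\alpha,\beta,\tau).\tag{6.1}$$

Substitute $\eta=g\zeta$ in $I_T(g)$, and write
$$\tau=|g|-T,\qquad\kappa=\langle g^{-1}\xi,\zeta\rangle-\langle g^{-1}o,\zeta\rangle.$$
By (2.1) and (2.2),
$$e^{h|g|}I_T(g)=\iiint a_1(\xi)a_2(\zeta)\varphi_1(g\zeta)\varphi_2(g^{-1}\xi)f_1(s)f_2(\tau-s+\kappa)e^{-h\kappa}\,d\nu(\xi)\,d\nu(\zeta)\,ds.$$
Where the integrand is nonzero, $\tau$ is bounded by (5.2). Hence $\kappa$ is bounded there too.

Suppose $(g^{-1}o,go,|g|-T)$ tends to $(\alpha,\beta,\tau)\in\mathcal V\times\mathcal V\times\mathbb R$. For $\zeta\ne\alpha$,
$$\langle go,g\zeta\rangle=2|g|-\langle g^{-1}o,\zeta\rangle\to\infty,$$
so $g\zeta\to\beta$. Similarly, $g^{-1}\xi\to\alpha$ for $\xi\ne\beta$. Hence $\kappa\to0$ almost everywhere. Dominated convergence yields
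$$e^{h|g|}I_T(g)\to\varphi_2(\alpha)\varphi_1(\beta)(f_1*f_2)(\tau).$$

By (P) and (6.1), this function has the same integral for $\mu$ and $\mu_*$. Such functions determine a measure on $U\times\mathbb R$, for a neighborhood $U$ of $(\alpha_0,\beta_0)$. Countably many such neighborhoods cover $\mathcal V\times\mathcal V$. Therefore $\mu=\mu_*$. ∎

**Proof of the orbit and volume formulas.** If $(g^{-1}o,go)\to(\alpha,\beta)\in\mathcal V\times\mathcal V$, then $gy\to\beta$ by (2.6). Hence
$$d(x,gy)-|g|=b_{gy}(x)+b_{g^{-1}o}(y)\to b_\beta(x)+b_\alpha(y).$$
Elements with $|g|<T-A$ contribute $O(e^{-hA}e^{hT})$ to the count. Apply (P) to the remaining elements, and then let $A\to\infty$. We get
$$e^{-hT}\#\{g:d(x,gy)\le T\}\to\int_{\{\tau\le-b_\beta(x)-b_\alpha(y)\}}e^{h\tau}\,d\mu_*=\rho(x)\rho(y),$$
where
$$\rho(x)=\frac1{\sqrt{h\,m(W)}}\int e^{-hb_\xi(x)}\,d\nu(\xi).$$
This function is positive and continuous, and it is $\Gamma$-invariant by (2.2). Integrating in $y$ over a bounded fundamental domain gives the volume formula. Lemma 3.2 justifies dominated convergence. ∎

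## 7. Closed geodesics

If $c$ is an axis of $\gamma$, then $b_{c^\pm}(\gamma x)=b_{c^\pm}(x)\mp\ell(\gamma)$. Therefore
$$\langle\gamma^{\pm1}o,c^\pm\rangle=|\gamma|+\ell(\gamma),\qquad\langle\gamma^{-1}o,c^+\rangle=|\gamma|-\ell(\gamma).$$
Suppose $(\gamma_n^{-1}o,\gamma_no)\to(\alpha,\beta)$, where $\alpha,\beta\in\mathcal V$ are distinct. By (2.6) and (2.4), any axes $c_n$ of $\gamma_n$ satisfy
$$(c_n^-,c_n^+)\to(\alpha,\beta),\qquad|\gamma_n|-\ell(\gamma_n)\to\langle\alpha,\beta\rangle.\tag{7.1}$$

If the endpoints of an axis $c$ of $\gamma$ lie in a fixed compact subset of $\Omega$, then
$$d(o,c)\le C,\qquad0\le|\gamma|-\ell(\gamma)\le2C.\tag{7.2}$$
To see this, apply (5.1) at the point of $c$ where $b_{c^-}=b_{c^+}$. Their common value is nonpositive.

Let $\mathcal P$ be the set of $\gamma\ne1$ that generate their own centralizer.

**Lemma 7.1.** *There is $h''<h$ such that, for each $A$, only $O(e^{h''T})$ nontrivial elements $\gamma\notin\mathcal P$ have $\ell(\gamma)\le T$ and an axis meeting $\bar B(o,A)$.*

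*Proof.* Fix a gate, and let $c$ be such an axis. If $c$ is free, then $\gamma=g_1gg_2$, where $g$ is counted by $N(\lfloor\ell(\gamma)\rfloor)$ and $|g_1|,|g_2|$ are bounded. By Lemma 3.2, there are $O(e^{h'T})$ such elements.

Suppose that $c$ crosses $g$. Any other axis $c'$ of $\gamma$ stays at bounded distance from $c$. For large $t$, we therefore have $\delta_g(c'(\pm t),c(\pm t))\le1$. By (3.3), $c'$ meets $gB$.

This applies to $zc$ for every $z$ in the centralizer of $\gamma$. So some $z\gamma^j$ moves a point of $c([0,\ell(\gamma)])$ into $gB$. Thus the powers of $\gamma$ have finite index in the centralizer. Being torsion-free, the centralizer is cyclic. Write $\gamma=\gamma_0^k$ with $k\ge2$. Then $\ell(\gamma_0)\le T/2$ and $k=O(T)$.

An axis of $\gamma_0$ meets $gB$, so $|g^{-1}\gamma_0g|\le T/2+C$. Also, $c$ meets every $\gamma_0^jgB$, at parameters $t_j$ that may be chosen with
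$$|t_{j+1}-t_j|\le T/2+C,\qquad t_{j+k}=t_j+\ell(\gamma).$$
Hence some $g_1=\gamma_0^jg$ has $|g_1|\le T/4+C_A$. Since $\gamma=g_1(g^{-1}\gamma_0g)^kg_1^{-1}$, Lemma 3.2 leaves $O(Te^{3hT/4})$ possibilities. ∎

Every nontrivial conjugacy class has a representative with an axis meeting $\bar B(o,\Delta)$. So it suffices to count the classes in $\mathcal P$.

For $\gamma\in\mathcal P$, choose an oriented unparametrized axis $c_\gamma$, equivariantly under conjugation. This is possible because the centralizer of $\gamma$ preserves each of its axes. Let $\gamma^\pm$ be the endpoints of $c_\gamma$.

Fix a nonnegative $f\in C_c(\mathbb R)$, and put
$$\omega_T(\gamma)=e^{-h\ell(\gamma)}f(\ell(\gamma)-T),\qquad \Sigma_T=\sum_{[\gamma]\subset\mathcal P}\ell(\gamma)\,\omega_T(\gamma),$$
where the sum is over conjugacy classes. We will show that
$$\Sigma_T\to\int f.\tag{7.3}$$

Take $F\in C_c(\Omega\times\mathbb R)$ with $0\le\bar F\le1$. Extend $F$ and $\bar F$ by zero off $\Omega\times\mathbb R$. The element $\gamma$ translates $\{(\gamma^-,\gamma^+)\}\times\mathbb R$ by $\ell(\gamma)$. Unfolding gives
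$$A_T:=\sum_{[\gamma]\subset\mathcal P}\omega_T(\gamma)\int_0^{\ell(\gamma)}\bar F(\gamma^-,\gamma^+,s)\,ds
=\sum_{\gamma\in\mathcal P}\omega_T(\gamma)\int_{\mathbb R}F(\gamma^-,\gamma^+,s)\,ds.$$

Adding the nontrivial elements outside $\mathcal P$, with arbitrary axes, changes the last sum by $o(1)$, by (7.2) and Lemma 7.1. Regard the enlarged sum as an integral against $\mu_T$. By (7.2), its integrands are uniformly bounded and vanish outside a fixed compact set. By (7.1), at $\mu_*$-almost every $(\alpha,\beta,\tau)$ they converge, in the sense of (P), to
$$e^{h\langle\alpha,\beta\rangle}f(\tau-\langle\alpha,\beta\rangle)\int F(\alpha,\beta,s)\,ds.$$
Consequently
$$A_T\to\frac{\int f}{m(W)}\int_W\bar F\,dm.\tag{7.4}$$

It remains to bound the time that closed geodesics spend where $\bar F<1$. The parameter $s$ corresponds to the point $x\in c_\gamma$ with $b_{\gamma^+}(x)=-s$. Translate $x$ into $\bar B(o,\Delta)$. The resulting conjugate $\gamma'$ satisfies $|\gamma'|\le\ell(\gamma')+2\Delta$, and the new parameter lies in $[-\Delta,\Delta]$. Unfolding again,
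$$0\le\Sigma_T-A_T\le\sum_{\substack{\gamma\in\mathcal P\\|\gamma|\le\ell(\gamma)+2\Delta}}\omega_T(\gamma)\int_{-\Delta}^{\Delta}(1-\bar F)(\gamma^-,\gamma^+,s)\,ds.$$
By (7.1) and (P),
$$\limsup_{T\to\infty}(\Sigma_T-A_T)\le\frac{\int f}{m(W)}\int_Q(1-\bar F)\,d\tilde m.\tag{7.5}$$
Let $\bar F$ increase to $1$ on $W$. Since $\tilde m(Q)<\infty$, (7.4) and (7.5) prove (7.3).

Thus the measures
$$\lambda_T=\sum_{[\gamma]\subset\mathcal P}\ell(\gamma)e^{-h\ell(\gamma)}\operatorname{Dirac}(\ell(\gamma)-T)$$
converge vaguely to Lebesgue measure. They are translates of a single locally finite measure on $[0,\infty)$, so their masses on unit intervals are uniformly bounded. Lengths are bounded below, so $T/(T+\tau)\le C(1+|\tau|)$ on the support of $\lambda_T$. These two bounds control the tail as $\tau\to-\infty$. With Lemma 7.1, we conclude that
$$Te^{-hT}P(T)=\int_{\tau\le0}\frac{T}{T+\tau}\,e^{h\tau}\,d\lambda_T(\tau)+o(1)\longrightarrow\frac1h.$$
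This completes the proof of Theorem A. ∎
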